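\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{remark}{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Var}{\operatorname{Var}}

\title{COLLECTIVE CHAOS IN DIFFUSIVELY COUPLED LATTICES OF EXPANDING MAPS WITH METASTABLE STATES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Place a mixing piecewise expanding interval map at every site of $\Z^d$, and couple nearest neighbors by linear diffusion. For $d\ge4$ and any coupling strength in $(0,1/2)$, we find an open set of maps for which the spatial average can follow every sequence, forever and to a prescribed accuracy. These lattices have stationary states of bounded variation whose spatial average has positive entropy. No such state exists for $d=1$. We also obtain collective oscillations of every period for $d\ge2$, and of every irrational frequency for $d\ge3$.
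\end{abstract}

\section{Introduction}

A large system whose parts are all chaotic may still move as a whole. The simplest quantity that detects such motion is the spatial average of the local variables, called the mean field. The standard model is a lattice of interval maps with diffusive coupling. For a given mixing, sufficiently expanding map and weak enough coupling, the mean field relaxes to a constant \cite{BS,KL}.

What else can happen has been debated since the 1980s. Bohr, Grinstein, He and Jayaprakash \cite{BGHJ} argued that short range interactions cannot sustain a chaotic mean field, because local chaos destroys the coherence of distant regions. Bennett et al.\ \cite{BGHJM} argued that oscillations of period greater than two need anisotropy to be stable. Chat\'e and Manneville \cite{CM} observed periodic and quasiperiodic mean fields in simulations.

Rigorous results beyond weak coupling come from comparison with probabilistic cellular automata. Gielis and MacKay \cite{GM} obtained several phases, including time-periodic ones, for couplings designed to preserve a Markov partition. Bardet and Keller \cite{BK} obtained a phase transition for a linear coupling to the north and east neighbors only; see also \cite{dM}. Rotating phases are known for stochastic spin systems with a continuous symmetry \cite{MS}. For mixing expanding maps and absolutely continuous initial data, we know of no proof that the symmetric diffusive coupling can sustain any collective motion. Nor do we know of an example of collective chaos with any short range coupling.

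In this paper we show that collective chaos does occur, for the diffusive coupling itself, and that it survives perturbation of the map and of the coupling strength. Our starting point is the idea used by Dolgopyat and Wright \cite{DW} for a single map. An expanding map with almost invariant sets behaves like a finite Markov chain whose transition probabilities are the sizes of its holes, and a growth lemma shows that the visits which spoil this picture are rare. On a lattice, the neighbors of a site determine which holes it sees. We prove a growth lemma that holds at all sites at once, and so reduce the lattice to a jump process with sparse defects. We then choose the holes so that this process corrects its own errors.

\section{Statement of the main results}

Let $I=[0,1]$ and $\N=\{0,1,\dots\}$. The lattice $\Lambda$ is $\Z^d$ unless we specify a torus $(\Z/L\Z)^d$, $L\ge3$. We write $|i-j|$ for the graph distance.

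\subsection{The local maps and their coupling}

For $f:I\to I$ and $0\le\ep<1/2$, define $T=\Phi_\ep\circ F$ on $I^\Lambda$ by
\[
(Fx)_i=f(x_i),\qquad (\Phi_\ep y)_i=(1-\ep)y_i+\frac{\ep}{2d}\sum_{|j-i|=1}y_j .
\]
Put $x(t)=T^tx$ and $y(t)=Fx(t)$. Let $\cF(\lambda,D)$ be the set of continuous maps $f$ with the following two properties.

\medskip
\noindent\textbf{(I)} \emph{Full branches:} $I$ is divided into finitely many closed intervals $Z$, called branches, and $f$ is a $C^2$ diffeomorphism from each of them onto $I$.

\noindent\textbf{(II)} \emph{Expansion and distortion:} $|f'|>\lambda$ and $|f''|<D|f'|^2$ on each branch.
\medskip

Two maps are close if their inverse branches are $C^2$-close.

Let $M_N(x)$ be the average of $x_i$ over $[-N,N]^d$. The \emph{mean field} is $M(x)=\lim_N M_N(x)$, when this limit exists. Constant configurations evolve by $f$, so singular measures must be excluded for the problem to have content. As in \cite{KK,KL}, we put
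\[
\Var\nu=\sup_i\sup_\varphi\int\partial_i\varphi\,d\nu ,
\]
where $\varphi$ ranges over $C^1$ functions of finitely many coordinates with $|\varphi|\le1$. A probability measure is \emph{regular} if $\Var\nu<\infty$. Its finite dimensional marginals then have densities of bounded variation. This is the class in which Keller and Liverani \cite{KL} prove uniqueness of the invariant measure at weak coupling.

\begin{prop}\label{P:finite}
Given $d$, $D$ and $\bar\ep<1/2$, the following hold for all large $\lambda$, all $f\in\cF(\lambda,D)$ and all $\ep\le\bar\ep$.
\begin{itemize}
\item[(a)] $\Var T^t_*\nu\le\Var\nu+C(f)$ for every regular $\nu$ and every $t$.
\item[(b)] On every torus, $T$ has a unique invariant density, and the iterates of every density converge to it in $L^1$.
\end{itemize}
\end{prop}

Part (a) goes back to \cite{KK}. By part (b), the persistent motion described below belongs to the infinite lattice alone.

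\subsection{The main results}

Fix any $\ep_*\in(0,1/2)$, and fix $\bar\ep\in(\ep_*,1/2)$. We say that a statement holds \emph{robustly} if it holds for all $\ep$ in a neighborhood of $\ep_*$ and all $f$ in a nonempty open set of maps to which Proposition \ref{P:finite} applies. A \emph{box measure} is a product of uniform distributions on intervals taken from a finite list. Box measures are regular.

\begin{thm}\label{T:chaos}
Let $d\ge4$ and $0<\delta<1/4$. The following hold robustly.
\begin{itemize}
\item[(a)] For every sequence $(\omega_t)_{t\ge1}$ in $I$ there is a box measure $\nu$ such that
\begin{equation}\label{E:follow}
\int|x_i(t)-\omega_t|\,d\nu\le\delta\qquad\text{for all } i\in\Z^d,\ t\ge1 .
\end{equation}
\item[(b)] There is a regular measure, invariant under $T$ and under translations, for which the process $1_{\{M(x(t))>1/2\}}$ has positive entropy.
\end{itemize}
\end{thm}

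The same map serves for all sequences. For a box measure and fixed $t$, the field $x_i(t)$ has finite range of dependence. Hence
\begin{equation}\label{E:lln}
M_N(x(t))-\int M_N(x(t))\,d\nu\longrightarrow0\qquad\nu\text{-a.s.}
\end{equation}
So \eqref{E:follow} implies that, for almost every orbit and at every time $t\ge 1$, all limit points of $M_N(x(t))$ lie within $\delta$ of $\omega_t$.

\begin{thm}\label{T:osc}
Let $\delta>0$.
\begin{itemize}
\item[(a)] Let $d\ge2$ and let $(\omega_t)$ be a periodic sequence in $I$. Robustly, \eqref{E:follow} holds for a box measure with the same interval at every site.
\item[(b)] Let $d\ge3$. Robustly, for every irrational $\beta$ there is a box measure such that, almost surely and for all $t\ge1$, all limit points of $M_N(x(t))$ lie within $\delta$ of $2\operatorname{dist}(t\beta,\Z)$.
\end{itemize}
\end{thm}

In part (a), both the dynamics and the initial measure have every symmetry of the lattice. Our last result shows that Theorem \ref{T:chaos}(b) needs a restriction on the dimension.

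\begin{thm}\label{T:one}
Let $d=1$, let $f$ be any measurable map, and let $\nu$ be a regular measure invariant under $T$ and under translations. If $\chi$ is a translation invariant measurable function with finitely many values, then the process $\chi(x(t))$ has zero entropy.
\end{thm}

\begin{remark}
We do not decide whether collective chaos occurs for $d=2,3$. Our maps are constructed for the purpose and have many branches. The initial measures in Theorems \ref{T:chaos}(a) and \ref{T:osc}(b) have independent coordinates, but their intervals are arranged in an ordered pattern. Thus we do not address the prediction of \cite{BGHJ} for identically distributed initial data.
\end{remark}

Theorems \ref{T:chaos} and \ref{T:osc} rest on Propositions \ref{P:sparse} and \ref{P:sim}, which are stated in Section \ref{S:prep}. Section \ref{S:jump} proves the Growth Lemma and Proposition \ref{P:sparse}. In Section \ref{S:main} we deduce the two theorems from Proposition \ref{P:sim}, and in Section \ref{S:sim} we derive that proposition from Proposition \ref{P:sparse} and Toom's stability theorem. Section \ref{S:one} treats $d=1$. Proposition \ref{P:finite} is proved in Appendix \ref{S:app}.

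\section{Preparatory material}\label{S:prep}

\subsection{Metastable sets and holes}

Fix a finite set $\cA$ of \emph{states} and a set $[n]=\{1,\dots,n\}$ of \emph{names}, $n\ge2$. A \emph{symbol} is a pair $a=(\alpha,r)\in\cA\times[n]$. A \emph{pattern} $c=(a;a_1,\dots,a_{2d})$ consists of a symbol and an unordered list of $2d$ symbols. A \emph{rule} is a map $\Theta$ from patterns to states such that $\Theta(a;a,\dots,a)=\alpha$ for $a=(\alpha,r)$.

We shall use pairwise disjoint closed intervals $J_a$, and pairwise disjoint closed intervals $K_c$, such that
\begin{equation}\label{E:K}
(1-\ep)J_a+\frac{\ep}{2d}(J_{a_1}+\dots+J_{a_{2d}})\subset K_c
\qquad\text{for } c=(a;a_1,\dots,a_{2d}).
\end{equation}
In particular $J_a\subset K_{(a;a,\dots,a)}$. The sets $Z\cap f^{-1}J_a$ are the \emph{holes}. We impose two more conditions on $f$.

\medskip
\noindent\textbf{(III)} \emph{Sizes of the holes:} Each branch $Z$ has a target $\alpha(Z)\in\cA$ such that
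\[
|Z\cap f^{-1}J_{(\alpha(Z),r)}|>\frac1n\Big(1-\frac1n\Big)|Z|\qquad\text{for all } r\in[n].
\]

\noindent\textbf{(IV)} \emph{Positions of the holes:} If $Z$ meets $K_c$, then $\alpha(Z)=\Theta(c)$.
\medskip

For large $n$ and $\lambda$, the sets $\bigcup_rJ_{(\alpha,r)}$ are then almost invariant under $f$. The coupling moves a point from $J_a$ into $K_c$, where the holes lead to the almost invariant set labeled by $\Theta(c)$.

\begin{lem}\label{L:maps}
Let a rule $\Theta$, a function $o:\cA\to I$ and $\delta'>0$ be given. There are intervals $J_a$, $K_c$ and a constant $D$ with the following properties. Each $J_{(\alpha,r)}$ lies within $\delta'$ of $o(\alpha)$, and \eqref{E:K} holds for $\ep$ near $\ep_*$. For every $\lambda$, the maps in $\cF(\lambda,D)$ satisfying \textbf{(III)} and \textbf{(IV)} form a nonempty open set.
\end{lem}

\begin{proof}
Associate with $c$ the linear form $(1-\ep_*)p_a+\frac{\ep_*}{2d}\sum_lp_{a_l}$ in the variables $(p_a)$. The form determines $c$: only $p_a$ has a coefficient above $1/2$, and the multiplicities of the $a_l$ can then be read off. Avoiding finitely many hyperplanes, choose $p_{(\alpha,r)}\in(0,1)$ within $\delta'/2$ of $o(\alpha)$ so that all the forms take different values. Let $K_c$ be small disjoint intervals centered at these values. Let $J_a$ be much smaller intervals centered at $p_a$.

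For each $\alpha$, take a smooth positive probability density on $I$ giving mass more than $\frac1n(1-\frac1n)$ to each $J_{(\alpha,r)}$. Let $\Pi_\alpha$ be its distribution function. Divide $I$ into $N$ equal branches, each meeting at most one $K_c$, and assign targets in accordance with \textbf{(IV)}. On $Z=[l/N,(l+1)/N]$ put
\[
f(x)=\Pi_{\alpha(Z)}^{-1}(Nx-l)\ \ (l\text{ even}),\qquad
f(x)=\Pi_{\alpha(Z)}^{-1}(l+1-Nx)\ \ (l\text{ odd}).
\]
This map is continuous and satisfies \textbf{(I)}, \textbf{(III)} and \textbf{(IV)}. Its minimal slope tends to infinity with $N$, while $|f''|/|f'|^2\le\max_\alpha\sup|\Pi_\alpha''/\Pi_\alpha'|$. All the conditions are open.
\end{proof}

\subsection{Defects and the simulation of automata}

Assume \textbf{(III)}. The state of site $i$ at time $t$ is $\alpha_i(t)=\alpha(Z)$, where $x_i(t)\in Z$. We ignore the null set of orbits that hit an endpoint of a branch. If $y_i(t)\in J_{(\alpha_i(t),r)}$, the site has name $r$ and symbol $(\alpha_i(t),r)$. If there is no such $r$, the site \emph{leaks}.

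Suppose that neither $i$ nor its neighbors leak at time $t$, and let $c$ be the pattern of their symbols. Then \eqref{E:K} and \textbf{(IV)} give
\begin{equation}\label{E:jump}
\alpha_i(t+1)=\Theta(c).
\end{equation}
Thus the lattice imitates the Markov chain in which states follow $\Theta$ and names are drawn afresh at every step.

Fix an integer $R$. We call $(i,t)$ a \emph{defect} if, at time $t$, site $i$ leaks or has the same name as a lexicographically earlier site within distance $2R$. A \emph{cube} $B$ is a ball in $\Z^{d+1}$ for the maximum norm, with integer radius $\rho(B)\ge1$. A random subfamily $\fB$ of a fixed finite family of cubes is \emph{$(\eta,\kappa)$-sparse} if
\[
\Prob(B_1,\dots,B_l\in\fB)\le\prod_{j=1}^l\eta e^{-\kappa\rho(B_j)}
\qquad\text{for all distinct } B_1,\dots,B_l .
\]

\begin{prop}\label{P:sparse}
There is $\kappa>0$, depending only on $\bar\ep$, with the following property. Given $d$, $R$ and $\eta>0$, let $n$ be large enough. Given in addition $\cA$, the intervals $J_a$ and $D$, let $\lambda$ be large enough. Suppose that $f\in\cF(\lambda,D)$ satisfies \textbf{(III)}, that $\ep\le\bar\ep$, and that $x$ is distributed according to a box measure made of intervals $J_a$. Then the defects in any finite subset of $\Z^d\times\N$ are almost surely covered by an $(\eta,\kappa)$-sparse family of cubes.
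\end{prop}

Let $G$ be the group of signed permutations of the coordinates of $\Z^d$. Let $\pi$ be the projection onto the last $d-2$ coordinates. Integer parts of vectors are taken coordinatewise. A cellular automaton on $\Z^0$ is just a self-map of its alphabet.

\begin{prop}\label{P:sim}
Let $d\ge2$, let $\varphi$ be a cellular automaton on $\Z^{d-2}$ with finite alphabet $\Sigma$, let $o:\Sigma\to I$, and let $\delta>0$. There are integers $k,R$ such that the following holds robustly. For any trajectories $\zeta_0,\dots,\zeta_{R-1}:\Z^{d-2}\times\N\to\Sigma$ of $\varphi$, there is a box measure $\nu$ with
\[
\int\Big|y_i(t_0+Rs)-\frac1{|G|}\sum_{g\in G}
o\big(\zeta_{t_0}(\pi\lfloor g^{-1}i/k\rfloor,s)\big)\Big|\,d\nu\le\delta
\]
for all $i\in\Z^d$, $0\le t_0<R$ and $s\in\N$. The interval at each site comes from a fixed finite list and is determined by finitely many values of the $\zeta_{t_0}$. It is the same at all sites if the $\zeta_{t_0}$ are constant in space.
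\end{prop}

\section{Reduction to the jump process}\label{S:jump}

\subsection{Growth of boxes}\label{S:growth}

The coupling maps boxes to slanted parallelepipeds, so the branches of $f$ do not give a Markov partition. We use standard pairs and a growth lemma instead, following the practice for billiards \cite{CD,ChM}. We work on a torus, with constants independent of its size.

Choose $\gamma>0$ with $\bar\ep(1+e^\gamma)<1$, and put $C_0=(1-\bar\ep(1+e^\gamma))^{-1}$. The matrix $A=\Phi_\ep^{-1}$ is symmetric, and its Neumann series gives
\begin{equation}\label{E:A}
\sum_i|A_{ji}|e^{\gamma|i-j|}\le C_0 .
\end{equation}
Put $D_1=2C_0D$ and take $\lambda\ge\max(2C_0,2D_1)$. A \emph{standard pair} is a box $Q=\prod_iQ_i\subset I^\Lambda$ with a probability density $h$ on $Q$ such that $|\partial_i\log h|\le D_1$ for all $i$.

We decompose the image of a standard pair as follows. First cut $Q$ into boxes $\prod_j(Q_j\cap Z_j)$, where the $Z_j$ are branches. Consider one of them, and let $Y=\prod_jY_j$ be its image under $F$. Let $\Gamma_j$ consist of the endpoints of $Y_j$ and of all the $J_a$, and put $\Delta_j(y)=\operatorname{dist}(y_j,\Gamma_j)$.

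Next subdivide $I^\Lambda$ by repeated bisection. A box $Q'$ with side lengths $\ell'_i$ is \emph{unresolved} if, for some $j$, the $j$th coordinate projection of $AQ'$ meets $\Gamma_j$. In that case take the first such $j$, and bisect the first side $i$ that maximizes $\ell'_ie^{-\gamma|i-j|}$. Resolved boxes are not divided further. The projection in question has length $\sum_l|A_{jl}|\ell'_l$. So \eqref{E:A} shows that, at the moment of bisection,
\begin{equation}\label{E:cut}
\Delta_j(y)\le C_0\,\ell'_i\,e^{-\gamma|i-j|}\qquad\text{for all } y\in AQ'.
\end{equation}
In particular, a side of a box containing $\Phi_\ep y$ is never bisected once it is shorter than $\min_j\Delta_j(y)/C_0$. Hence almost every point ends in a resolved box.

For a resolved box, $AQ'$ is either contained in $Y$ or disjoint from it. The boxes of the first kind partition $\Phi_\ep Y$ up to a null set. On each of them the logarithm of the image density has partial derivatives bounded by $C_0(D_1/\lambda+D)\le D_1$. They are therefore standard pairs.

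Start from a standard pair and iterate. This gives increasing countable partitions $\cP_t$ of the initial box such that, conditionally on $\cP_t$, the law of $x(t)$ is a standard pair. Denote its side lengths by $\ell_i(t)$. Let $\bar\Delta_j(t)$ be the supremum of $\Delta_j(y(t))$ over the element of $\cP_{t+1}$. States, names and leaks at time $t$ are constant on that element.

Identify the torus with $(-L/2,L/2]^d$, order its sites lexicographically, and define defects as before. Adapting the terminology of \cite{DW}, call a defect $(j,t)$ \emph{essential} if $\ell_j(t)\ge\lambda^{-1/2}$. Put
\[
U_j(t)=\max\Big(1,\frac{\lambda^{-1/2}}{\ell_j(t)}\Big),\qquad
V_j(t)=\frac{2C_0\lambda^{-1/2}\min(1,\lambda\ell_j(t))}{\bar\Delta_j(t)},
\]
\[
W_j(t)=V_j(t)^{1/2}+1_{\{(j,t)\text{ is an essential defect}\}} .
\]
Both $V_j(t)$ and $W_j(t)$ are $\cP_{t+1}$-measurable.

\begin{lem}[Growth Lemma]\label{L:growth}
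\leavevmode
\begin{itemize}
\item[(a)] $U_i(t+1)\le\max\big(1,\ \max_je^{-\gamma|i-j|}V_j(t)U_j(t)\big)$.
\item[(b)] For every finite $S\subset\Lambda\times\N$,
\[
\E\prod_{(j,t)\in S}W_j(t)\le\vartheta^{|S|},\qquad
\vartheta=C\lambda^{-1/4}+\frac{2+4(4R+1)^d}{n},
\]
where $C$ depends only on $\bar\ep$, $D$ and the number of symbols.
\end{itemize}
\end{lem}

\begin{proof}
(a) If side $i$ was never bisected, then $U_i(t+1)=1$. Otherwise apply \eqref{E:cut} to its last bisection. This gives $\ell_i(t+1)\ge e^{\gamma|i-j|}\bar\Delta_j(t)/(2C_0)$ for some $j$. It remains to use $1/\min(1,\lambda\ell_j(t))\le U_j(t)$.

(b) Condition on $\cP_t$ and omit $t$. Replacing $\bar\Delta_j$ by $\Delta_j(y)$ in $V_j$ gives a variable $\tilde V_j\ge V_j$ that depends on $x_j$ alone. Condition also on the coordinates preceding $j$. Since $Q$ is a product, the logarithm of the conditional density of $x_j$ is $D_1$-Lipschitz on $Q_j$. So this density is at most $e^{D_1}/\ell_j$. It varies by a factor at most $2$ on each branch, because branches are shorter than $1/\lambda$.

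Let $N_0$ bound the cardinality of $\Gamma_j$. In a branch $Z\subset Q_j$, the set $\{\Delta_j\le s\}$ has length at most $2N_0se^D|Z|$. At most two branches are only partly in $Q_j$, and in each of them this set has length at most $2N_0s/\lambda$. Its conditional probability is thus at most $C's/\min(1,\lambda\ell_j)$. Hence, conditionally,
\begin{equation}\label{E:tail}
\Prob(\tilde V_j\ge v)\le C''\lambda^{-1/2}/v\quad(v>0),\qquad
\E\,\tilde V_j^{1/2}\le2\sqrt{C''}\,\lambda^{-1/4}.
\end{equation}

If $\ell_j\ge\lambda^{-1/2}$, the two partial branches have probability at most $2e^{D_1}\lambda^{-1/2}$. In a full branch, by \textbf{(III)}, leaks occupy a fraction less than $1/n$, and each name occupies a fraction less than $2/n$. The preceding coordinates exclude at most $(4R+1)^d$ names.

Therefore the variable obtained from $W_j$ by replacing $V_j$ with $\tilde V_j$ has conditional expectation at most $\vartheta$. It depends only on $x_j$ and the preceding coordinates. Integrate out the points of $S$ with the latest time, in decreasing order of sites, and then repeat with the earlier times.
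\end{proof}

\subsection{Covering the defects}

\begin{proof}[Proof of Proposition \ref{P:sparse}]
The defects in the given finite set are determined by finitely many initial coordinates. Take $L$ so large that these lie in $[-L/4,L/4]^d$, and work on the torus up to a fixed time. Take $\lambda$ so large that $U_i(0)=1$ for all $i$.

A \emph{chain} is a sequence $(i_0,t),(i_1,t-1),\dots,(i_l,t-l)$ with $1\le l\le t$. Its first point is its \emph{tip}, and the other points form its \emph{body}. Its \emph{size} is $r=l+\sum_{q=1}^l|i_q-i_{q-1}|$. It is \emph{heavy} if the product of $W$ over its body is at least $e^{\gamma(r-l)/2}$.

Every defect belongs to a heavy chain. For an essential defect $(i,t)$, take the chain $(i,t+1),(i,t)$. At any other defect $U_i(t)>1$, and we iterate Lemma \ref{L:growth}(a) backwards until we reach a point where $U=1$.

Go through the heavy chains in order of nonincreasing size. Keep a chain if its body is disjoint from the bodies of those already kept. Every heavy chain meets a kept chain that is at least as large. So every defect is within maximum-norm distance $2r$, on the torus, of the tip of a kept chain of some size $r$. For points of $[-L/4,L/4]^d$, distances in $\Z^d$ to points of $(-L/2,L/2]^d$ are at most three times the distances on the torus. We therefore let $\fB$ consist of the cubes of radius $6r$ centered at these tips.

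By Lemma \ref{L:growth}(b) and Markov's inequality, given chains with disjoint bodies are all heavy with probability at most the product of their weights $\vartheta^le^{-\gamma(r-l)/2}$. The total weight of the chains with a given tip and size $r$ is at most
\[
e^{-\gamma r/4}\sum_{l\ge1}\Big(\vartheta e^{\gamma/4}\sum_{u\in\Z^d}e^{-\gamma|u|/4}\Big)^l .
\]
This is at most $\eta e^{-\gamma r/4}$ once $\vartheta$ is small, which we arrange by choosing first $n$ and then $\lambda$. Distinct cubes of $\fB$ come from chains with disjoint bodies. Thus $\fB$ is $(\eta,\gamma/24)$-sparse.
\end{proof}

\section{Proof of Theorems \ref{T:chaos} and \ref{T:osc}}\label{S:main}

Here we apply Proposition \ref{P:sim} to three automata. Since $x_i(t+1)$ is a convex combination of the $y_j(t)$, a bound on $\int|y_j(t)-\omega_{t+1}|\,d\nu$ that holds for all $j$ gives the same bound in \eqref{E:follow}.

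\begin{proof}[Proof of Theorem \ref{T:chaos}]
(a) We store the sequence on an infinite H-tree, the layout used to distribute a clock signal over a chip \cite{FK}. Let $O_l$ be the set of odd multiples of $2^l$, and put $\tau_l(u)=\operatorname{dist}(u,O_{l+1})$. For $l\ge0$ define subsets of $\Z^2$, and a height on each, by
\begin{align*}
X_l&=\{(u,v):v\in O_l,\ 1\le\tau_l(u)\le2^l\}, & h(u,v)&=3\cdot2^l-2-\tau_l(u),\\
X_l'&=\{(u,v):u\in O_{l+1},\ 1\le\tau_l(v)\le2^l\}, & h(u,v)&=4\cdot2^l-2-\tau_l(v).
\end{align*}
On $X_l$ the $2$-adic valuation of $v$ is $l$ and that of $u$ is at most $l$. On $X'_l$ the valuation of $u$ is $l+1$ and that of $v$ is at most $l$. So all these sets are disjoint.

From a point of $X_l$, move $u$ one step toward $O_{l+1}$. From a point of $X'_l$, move $v$ one step toward $O_{l+1}$. The first move ends in $X_l\cup X'_l$ and the second in $X'_l\cup X_{l+1}$. Each raises $h$ by one. The points of height zero are exactly those with both coordinates odd.

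Let $\mathcal V\ni0$ be a finite $\delta/2$-dense subset of $I$. A cell of our automaton holds an arrow pointing to a neighbor, a flag, and two elements of $\mathcal V$, called its register and its display. Arrows and flags never change. At each step a cell copies the register of the cell to which it points. At the same time it sets its display to the largest register among the flagged cells within maximum-norm distance $1$, or to $0$ if there are none. The function $o$ is the display. If $d>4$, the additional coordinates are ignored.

Let $(w_s)_{s\ge0}$ be a sequence in $\mathcal V$. Let the arrows on the tree follow the moves above, and flag exactly the points of height zero. Put $w_{h+1}$ in each register of height $h$, and $w_0$ in every display. Fix the remaining entries arbitrarily. At time $s$ the registers of height $h$ hold $w_{h+1+s}$, and so every cell displays $w_s$.

Apply Proposition \ref{P:sim} with accuracy $\delta/2$. Let $\zeta_{t_0}$ be the trajectory just described, with $w_s$ the least point of $\mathcal V$ within $\delta/2$ of $\omega_{t_0+Rs+1}$. This proves \eqref{E:follow}.

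(b) Let $\omega\in\{0,1\}^\N$ be a sequence of fair coin tosses. Given $\omega$, let $x$ have the box measure from (a), which depends measurably on $\omega$. Act on pairs $(\omega,x)$ by the product of the shift and $T$, and also by translations of $x$. These are commuting continuous maps of a compact space. Average the joint law over the times $1,\dots,N$ and the translations in $[-N,N]^d$, and take a weak limit point.

The limit is invariant under all these maps. Under it $\omega$ is still a sequence of fair coin tosses, and $\E|x_i-\omega_0|\le\delta$ for every $i$. The law of $x$ is regular, by Proposition \ref{P:finite}(a) and because $\Var$ is convex and weakly lower semicontinuous.

By the ergodic theorem $M(x)$ exists almost surely, and $\E|M(x)-\omega_0|\le\delta$. Thus $\chi_t=1_{\{M(x(t))>1/2\}}$ differs from $\omega_t$ with probability at most $2\delta$. Write $H$ for Shannon entropy and $H_2$ for the binary entropy function. Fano's inequality gives
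\[
H(\chi_0,\dots,\chi_{t-1})\ge t\log2-\sum_{s<t}H(\omega_s\mid\chi_s)\ge t\,\big(\log2-H_2(2\delta)\big).
\]
The last factor is positive because $\delta<1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:osc}]
(a) Let $q$ be the period, and index $\omega$ by $\Z/q\Z$. Take $\Sigma=(\Z/q\Z)^2$, let $\varphi$ act at each cell by $(u,v)\mapsto(u+v,v)$, and put $o(u,v)=\omega_{u+1}$. Apply Proposition \ref{P:sim} to the spatially constant trajectories $\zeta_{t_0}(z,s)=(t_0+Rs,R)$.

(b) Take $\Sigma=\{0,1\}^2$ and $o(u,v)=|u-v|$. Let $\varphi$ shift the first component along the first axis of $\Z^{d-2}$ and fix the second. Let $\chi$ be the indicator of $[0,1/2)+\Z$, and use the trajectories
\[
\zeta_{t_0}(z,s)=\big(\chi(z_1R\beta+(t_0+Rs+1)\beta),\ \chi(z_1R\beta)\big).
\]
Put $t=t_0+Rs+1$. The sequence $z_1R\beta$ is equidistributed modulo one. So for each $g$, the spatial average of the corresponding term in Proposition \ref{P:sim} is
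\[
\int_0^1|\chi(u+t\beta)-\chi(u)|\,du=2\operatorname{dist}(t\beta,\Z).
\]
Since $M_N(x(t))-M_N(y(t-1))\to0$, the claim follows from \eqref{E:lln}.
\end{proof}

\section{Proof of Proposition \ref{P:sim}}\label{S:sim}

Write $\cN_l=\{u\in\Z^d:|u|\le l\}$. Choose $b\ge2$ such that $\varphi$ has range at most $b-1$. Following G\'acs and Reif \cite{GR}, define an automaton on $\Z^d$ in two stages. First each cell $z$ takes the letter held by at least two of $z$, $z+e_1$, $z+e_2$, and keeps its own letter if there is no such letter. Then $\varphi$ is applied along the last $d-2$ coordinates. Let $\psi:\Sigma^{\cN_b}\to\Sigma$ be the resulting local rule.

We run $\psi$ on sublattices of spacing $k$, and put $R=bk+1$. The integers $k$ and $n\ge3^d$ are chosen in Section \ref{S:stab}.

\subsection{A rule with no preferred direction}\label{S:rule}

The automaton $\psi$ distinguishes directions, while a pattern does not. We therefore run a copy of $\psi$ in every frame $g\in G$, and let a site identify a frame by the names of its neighbors. Random names are a familiar way to break symmetry in distributed computing \cite{IR}.

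We need the fact that every automorphism of the graph $\cN_R$ fixing $0$ belongs to $G$. Indeed, two neighbors of $0$ are opposite exactly when $0$ is their only common neighbor. After composing with an element of $G$, we may thus assume that $\cN_1$ is fixed pointwise. Now a point $u$ with $|u|\ge2$ is determined by its neighbors closer to $0$. If there is only one, $u$ is the next point on the same half-axis. Otherwise each coordinate of $u$ is the one of largest modulus among these neighbors. Induction on $|u|$ finishes the argument.

A \emph{key} is an element of $[n]^{\cN_1}$. A \emph{table} is a function from a nonempty set of keys to $\Sigma$; when evaluated outside its domain, it returns a fixed letter. A \emph{record} consists of a name, a second name called the \emph{old name}, and a table. A \emph{picture} consists of a record, called its root, and a set of ordered pairs of records, called its edges.

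A state $\alpha\in\cA$ consists of an old name, a table, and pictures $P^1,\dots,P^{R-1}$. Thus $\cA$ is finite, and each symbol determines a record. Let $o(\alpha)$ be the mean of $o$ over the entries of the table.

On constant patterns $\Theta$ is already prescribed. For any other pattern, let $m$ be the central record and $m_1,\dots,m_{2d}$ the other records. Form pictures $\hat P^1,\dots,\hat P^R$ as follows.
\begin{itemize}
\item $\hat P^1$ has root $m$ and edges $(m,m_l)$, $(m_l,m)$, for $1\le l\le 2d$.
\item $\hat P^{l+1}$ has the root of the central $P^l$. Its edges are all the edges of the pictures $P^l$ of the $2d+1$ symbols.
\end{itemize}
The new state has pictures $\hat P^1,\dots,\hat P^{R-1}$. Its old name and table are computed from $\hat P^R$.

A \emph{chart} is a map $\iota$ from $\cN_R$ to records with pairwise distinct names, such that $\iota(0)$ is the root of $\hat P^R$ and the edges of $\hat P^R$ are exactly the pairs $(\iota(u),\iota(u'))$ with $|u-u'|=1$. If there is no chart, the new state takes the old name and the table of the root.

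If there is a chart $\iota$, then by the fact above the charts are exactly the maps $\iota\circ g$, $g\in G$. In this case the name of the root becomes the old name of the new state. For $|u|<R$, let $\sigma_\iota(u)$ be the value of the table of $\iota(u)$ at the key $(\text{old name of }\iota(u+u'))_{u'\in\cN_1}$. The new table has one entry for each chart, namely
\[
(\text{name of }\iota(u'))_{u'\in\cN_1}\ \longmapsto\ \psi\big((\sigma_\iota(ku))_{u\in\cN_b}\big).
\]
These $|G|$ keys are distinct. No ordering of the neighbors was used, so $\Theta$ is a rule.

Take intervals and a map from Lemma \ref{L:maps}. Let $\sigma^g(i,t)$ be the value of the table of site $i$ at time $t$ at the key formed by the old names of the sites $i+gu'$, $u'\in\cN_1$, at that time. Call $(i,t)$ \emph{good} if there is no defect within maximum-norm distance $R+1$ of it.

\begin{lem}\label{L:frames}
Prescribe a letter for each $g\in G$, $i\in\Z^d$ and $0\le t<R$. There is a box measure such that, almost surely, the following hold at every good point $(i,t)$.
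\begin{itemize}
\item[(a)] If $t<R$, then $\sigma^g(i,t)$ is the prescribed letter.
\item[(b)] If $t\ge R$, then $\sigma^g(i,t)=\psi\big((\sigma^g(i+kgu,t-R))_{u\in\cN_b}\big)$.
\item[(c)] $o(\alpha_i(t))=|G|^{-1}\sum_go(\sigma^g(i,t))$.
\end{itemize}
The interval at $i$ depends only on $i$ and the letters prescribed there. If the letters depend on $t$ alone, the same interval can be used at all sites.
\end{lem}

\begin{proof}
Let $r(i)\in[n]$ encode $i$ modulo $3\Z^d$. The keys $(r(i+gu'))_{u'\in\cN_1}$, $g\in G$, are distinct. For $t<R$, let $\tau_{i,t}$ be the table sending them to the prescribed letters. If the letters depend on $t$ alone, we may instead take $r\equiv1$ and tables with a single key.

Let $\alpha_i$ be the state with old name $r(i)$ and table $\tau_{i,0}$, whose picture $P^{R-t}$, for $1\le t<R$, has root $m=(1,r(i),\tau_{i,t})$ and the single edge $(m,m)$. Distribute $x_i$ uniformly on $J_{(\alpha_i,1)}$. Then $\alpha_i(0)=\alpha_i$, by \textbf{(IV)} and the value of $\Theta$ on constant patterns.

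Let $(i,t)$ be good, with $t\ge 1$, and let $|j-i|\le1$. The picture $\hat P^R$ formed at $j$ in the step to time $t$ is built from symbols within distance $R$ of $j$ during the preceding $\min(t,R)$ steps. None of these sites leaks, and at each time their names are distinct. So all the patterns involved are nonconstant, and \eqref{E:jump} applies to them.

If $t<R$, this picture has the root of the initial $P^{R-t}$ at $j$ and contains a loop. It has no chart. Site $j$ therefore receives the old name $r(j)$ and the table $\tau_{j,t}$, which gives (a).

If $t\ge R$, induction on $l$ shows that the picture $\hat P^l$ formed at a site $j'\in j+\cN_{R-l}$ in the step to time $t-R+l$ is the graph $j'+\cN_l$, rooted at $j'$ and labeled by the records of time $t-R$. Hence the charts at $j$ are the maps $u\mapsto(\text{record of }j+gu\text{ at time }t-R)$. The old name of $j$ at time $t$ is its name at time $t-R$. So the key used to read $\sigma^g(i,t)$ is the key written by the chart corresponding to $g$, which gives (b).

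In both cases, and for $t=0$, the table contains just the keys that are read, and each is read equally often. This gives (c).
\end{proof}

\subsection{Correction of errors}\label{S:stab}

We use the following theorem of Toom \cite{T}; see also the exposition in \cite{P}.

\begin{prop}[Toom]\label{P:toom}
Let $\Psi$ be a monotone cellular automaton on $\{0,1\}^{\Z^d}$ that fixes the zero configuration and takes every configuration with finitely many ones to it in finitely many steps. For every $\delta'>0$ there is $p\in(0,1)$ with the following property. Let $\mathcal E$ be a random set of space-time points such that $\Prob(S\subset\mathcal E)\le p^{|S|}$ for all finite $S$. Let $\bar e$ start from the zero configuration and, at later times, equal $1$ on $\mathcal E$ and follow $\Psi$ elsewhere. Then $\Prob(\bar e(z,s)=1)\le\delta'$ for all $(z,s)$.
\end{prop}

We apply it with $\delta'=\delta/(|G|+1)$ and
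\[
\Psi(e)(z)=\max_{u\in\cN_{b-1},\ u_1=u_2=0}
\operatorname{maj}\big(e(z+u),e(z+u+e_1),e(z+u+e_2)\big).
\]
If the ones of $e$ lie in $\{z_1\ge c_1,\ z_2\ge c_2,\ z_1+z_2\le c_3\}$, then those of $\Psi(e)$ lie in the same set with $c_3$ decreased by one. So the hypothesis holds. Note that $p$ does not depend on $k$.

The union of a sparse family need not satisfy the condition on $\mathcal E$, since the probability of a cube decays only with its radius. The next lemma replaces a cube by a set whose size is linear in the radius. Creating a large island by few errors is a device of Fern\'andez and Toom \cite{FT}.

\begin{lem}\label{L:spider}
For every cube of radius $m$ there is a set of at most $7(d+1)m$ points, within maximum-norm distance $3(d+1)m$ of its center, with the following property. If $\mathcal E$ contains this set and $\bar e$ starts before it, then $\bar e=1$ on the cube.
\end{lem}

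\begin{proof}
Put $m'=(d+1)m$ and write $z=(z_1,z_2,z')$. Translate so that the cube is centered at $z=(-dm,-dm,0)$ and $s=0$. Our set lies in the plane $z'=0$. It consists of the two segments $[-m',0]\times\{0\}$ and $\{0\}\times[-m',0]$ at time $-3m'$, together with the origin at all times from $-3m'$ to $m$.

While the origin is held at $1$, both segments remain at $1$. A point takes the value $1$ whenever its neighbors in the directions $e_1$ and $e_2$ had that value. By induction on $|z_1|+|z_2|$, the square $[-m',0]^2$ in the plane $z'=0$ is filled with ones at all times in $[-m',m]$.

Let $Q_l$ be the part of $[-m',0]^2$ where $z_1+z_2\le-l$. Each point of $Q_{l+1}$ lies in $Q_l$, and so does at least one of its neighbors in the directions $e_1$, $e_2$. By induction on $l=|z'|$, we get $\bar e=1$ on $Q_l\times\{z'\}$ at all times in $[-m'+l,m]$. On the cube $l\le(d-2)m$ and $z_1+z_2\le-2(d-1)m$, so the cube is covered.
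\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sim}]
In Lemma \ref{L:frames}, prescribe the letter $\zeta_t(\pi\lfloor g^{-1}i/k\rfloor,0)$ at $(g,i,t)$. Fix $g\in G$, $z_0\in[0,k)^d\cap\Z^d$ and $0\le t_0<R$. Call $(g(z_0+kz),t_0+Rs)$ the \emph{position} of $(z,s)$. Let $e(z,s)=1$ if $\sigma^g$ at this position differs from $\zeta_{t_0}(\pi z,s)$, and let $e(z,s)=0$ otherwise. A vote among three letters is correct if two of them are correct. So at points whose position is good, Lemma \ref{L:frames} gives
\begin{equation}\label{E:dom}
e(z,0)=0,\qquad e(z,s)\le\Psi(e(\cdot,s-1))(z)\quad(s\ge1).
\end{equation}

Fix a point $(z^*,s^*)$ with $s^*\ge0$. Its backward cone $\{(z,s):0\le s\le s^*,\ |z-z^*|\le b(s^*-s)\}$ is finite. Let $\fB$ be the family of Proposition \ref{P:sparse}, covering the defects within distance $R+1$ of the positions of the points of this cone.

For a cube $B$, consider the points whose positions are within distance $R+1$ of $B$. They lie in a cube of radius $\lceil2(\rho(B)+R+1)/k\rceil$ centered at one of them. Let $S(B)$ be the set that Lemma \ref{L:spider} assigns to this cube, or the empty set if there are no such points. Then
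\[
|S(B)|\le C_1(\rho(B)/k+1),\qquad C_1=C_1(d,b).
\]
A given point belongs to $S(B)$ for at most $C_2\rho^{d+1}$ cubes of radius $\rho$, where $C_2=C_2(d,b,k)$.

Put $\mathcal E=\bigcup_{B\in\fB}S(B)$, and define $\theta$ by $e^{1-\theta}=p$. For a finite set $S$ let $c_B=e^{\theta|S\cap S(B)|}-1$. Expanding the product below and using sparseness, we find
\begin{align*}
\Prob(S\subset\mathcal E)
&\le e^{-\theta|S|}\,\E\prod_{B\in\fB}(1+c_B)
\le e^{-\theta|S|}\exp\Big(\sum_B\eta e^{-\kappa\rho(B)}c_B\Big)\\
&\le e^{-\theta|S|}\exp\Big(|S|\,\eta\,C_2\sum_{\rho\ge1}\rho^{d+1}e^{-\kappa\rho+\theta C_1(\rho/k+1)}\Big).
\end{align*}

We now choose the constants. Take $k\ge2\theta C_1/\kappa$, which fixes $R$ and makes the series converge. Take $\eta$ so small that the last exponential is at most $e^{|S|}$. Take $n$ from Proposition \ref{P:sparse}, which fixes $\cA$ and $\Theta$. Take the intervals and $D$ from Lemma \ref{L:maps}. Finally take $\lambda$ large enough for Propositions \ref{P:finite} and \ref{P:sparse}. None of these choices depends on the trajectories or on $(z^*,s^*)$. We obtain $\Prob(S\subset\mathcal E)\le p^{|S|}$.

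Start $\bar e$ at a negative time earlier than all the finitely many possible sets $S(B)$. By Lemma \ref{L:spider}, $\bar e=1$ at every point of the cone whose position is not good. By \eqref{E:dom} and monotonicity, $e\le\bar e$ on the whole cone. So, with probability at least $1-\delta'$, the position of $(z^*,s^*)$ is good and $e(z^*,s^*)=0$.

Every $(i,t)$ is a position for each $g$. Hence, with probability at least $1-|G|\delta'$, it is good and all the letters $\sigma^g(i,t)$ are correct. In that event $y_i(t)$ is within $\delta'$ of $o(\alpha_i(t))$, which by Lemma \ref{L:frames}(c) is the average in the statement. The integral is therefore at most $(|G|+1)\delta'=\delta$.
\end{proof}

\section{Proof of Theorem \ref{T:one}}\label{S:one}

\begin{proof}
We show that a block of $N$ sites carries only $o(N)$ information about translation invariant quantities. Write $\mathsf I$ for mutual information.

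Let $h_j$ be the conditional density of $x_0$ given $x_{-j},\dots,x_{-1}$, and put $E_j=\E\log h_j(x_0)\ge0$. The supremum of a compactly supported function on the line is at most its variation. Applying this to the marginal density of $\nu$ along lines in the direction $x_0$ gives $\E\operatorname{ess\,sup}h_j\le\Var\nu$. By Jensen's inequality, $E_j\le\log\Var\nu$. For $l>j$,
\[
E_l-E_j=\mathsf I(x_0;\,x_{-l},\dots,x_{-j-1}\mid x_{-j},\dots,x_{-1})\ge0 .
\]
So $E_j$ increases to a finite limit $E_\infty$.

Let $Y$ be translation invariant with finitely many values. Approximating $Y$ by local functions and translating them, we see that $Y$ is a limit in probability of functions $Y_l$ of $x_{-l},\dots,x_{-1}$ with the same range. Since $H(Y\mid Y_l)\to0$, it follows that $\mathsf I(x_0;Y\mid x_{-j},\dots,x_{-1})\le E_\infty-E_j$. The chain rule and translation invariance give
\begin{equation}\label{E:info}
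\mathsf I(x_1,\dots,x_N;Y)\le\sum_{j=0}^{N-1}(E_\infty-E_j)=o(N),
\end{equation}
uniformly in $Y$.

Given $\delta>0$, choose a finite valued function $\chi'$ of $x_{-r},\dots,x_r$ with $H(\chi\mid\chi')\le\delta$. The variable $Y=(\chi(x(s)))_{0\le s<t}$ is translation invariant. All the $\chi'(x(s))$ with $s<t$ are determined by the $x_i$ with $|i|\le r+t$. By \eqref{E:info} and the invariance of $\nu$, we get $H(Y)\le o(t)+t\delta$. As $\delta$ is arbitrary, the entropy is zero.
\end{proof}

\appendix
\section{Proof of Proposition \ref{P:finite}}\label{S:app}

\begin{proof}
(a) On a torus, $\Var\nu$ is the largest total variation of the partial derivatives of the density, extended by zero. Apply the one-dimensional Lasota--Yorke inequality \cite{LY73} in the direction $i$. The transfer operators of the other coordinates commute with $\partial_i$ and do not increase total mass. Hence $\Var F_*\nu\le(2/\lambda)\Var\nu+C_f$, with $C_f$ independent of $L$. By the chain rule and \eqref{E:A}, the coupling multiplies $\Var$ by at most $C_0$. For $\lambda\ge4C_0$, iteration gives $\Var T^t_*\nu\le\Var\nu+2C_0C_f$. On $\Z^d$, a local function of $x(t)$ involves finitely many initial coordinates, so the bound follows from the one on a large torus.

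(b) Start from the uniform density on a box, and use the construction of Section \ref{S:growth} with no intervals $J_a$. Put $\mathcal Z(t)=\sum_iU_i(t)^{1/2}$. By Lemma \ref{L:growth}(a) and \eqref{E:tail},
\[
\E\,\mathcal Z(t+1)\le|\Lambda|+C\lambda^{-1/4}\sum_{u\in\Z^d}e^{-\gamma|u|/2}\;\E\,\mathcal Z(t)
\le|\Lambda|+\tfrac12\E\,\mathcal Z(t),
\]
if $\lambda$ exceeds a constant independent of $L$. So for all large $t$, we have $\max_iU_i(t)\le(5|\Lambda|)^2$ with probability at least $1/2$.

By \eqref{E:tail}, given $\cP_t$, all the $V_j(t)$ are at most $1/2$ with probability at least $2^{-|\Lambda|}$. In that event $\max_iU_i(t+1)\le\max(1,\frac12\max_iU_i(t))$. Repeating this a bounded number of times, we see that for all large $t$ every $U_i(t)$ equals $1$ with probability at least some $p_L>0$.

In that case every side has length at least $\lambda^{-1/2}\ge2/\lambda$, so the box contains a product of branches. The density on the box is at least $e^{-D_1|\Lambda|}$. Hence the density of $x(t+1)$ is at least $h_*=c\,1_{\Phi_\ep(I^\Lambda)}$, where $c>0$ does not depend on the initial box.

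Convex combinations of uniform densities on boxes are dense among all densities. So the transfer operator $\mathcal L$ of $T$ satisfies $\|(h_*-\mathcal L^th)^+\|_{L^1}\to0$ for every density $h$. By the lower function theorem of Lasota and Yorke \cite{LY82}, the existence of a nonzero $h_*\ge0$ with this property implies that $\mathcal L^th$ converges in $L^1$ to a unique invariant density.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} J.-B. Bardet and G. Keller, Phase transitions in a piecewise expanding coupled map lattice with linear nearest neighbour coupling, \emph{Nonlinearity} 19 (2006), 2193--2210.

\bibitem{BGHJM} C. H. Bennett, G. Grinstein, Y. He, C. Jayaprakash and D. Mukamel, Stability of temporally periodic states of classical many-body systems, \emph{Phys. Rev. A} 41 (1990), 1932--1935.

\bibitem{BGHJ} T. Bohr, G. Grinstein, Y. He and C. Jayaprakash, Coherence, chaos, and broken symmetry in classical, many-body dynamical systems, \emph{Phys. Rev. Lett.} 58 (1987), 2155--2158.

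\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, Spacetime chaos in coupled map lattices, \emph{Nonlinearity} 1 (1988), 491--516.

\bibitem{CM} H. Chat\'e and P. Manneville, Collective behaviors in spatially extended systems with local interactions and synchronous updating, \emph{Progr. Theoret. Phys.} 87 (1992), 1--60.

\bibitem{CD} N. Chernov and D. Dolgopyat, Brownian Brownian motion I, \emph{Mem. Amer. Math. Soc.} 198 (2009), no. 927.

\bibitem{ChM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem{DW} D. Dolgopyat and P. Wright, The diffusion coefficient for piecewise expanding maps of the interval with metastable states, \emph{Stoch. Dyn.} 12 (2012), 1150005.

\bibitem{FT} R. Fern\'andez and A. Toom, Non-Gibbsianness of the invariant measures of non-reversible cellular automata with totally asymmetric noise, \emph{Ast\'erisque} 287 (2003), 71--87.

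\bibitem{FK} A. L. Fisher and H. T. Kung, Synchronizing large VLSI processor arrays, \emph{IEEE Trans. Comput.} C-34 (1985), 734--740.

\bibitem{GR} P. G\'acs and J. Reif, A simple three-dimensional real-time reliable cellular array, \emph{J. Comput. System Sci.} 36 (1988), 125--147.

\bibitem{GM} G. Gielis and R. S. MacKay, Coupled map lattices with phase transition, \emph{Nonlinearity} 13 (2000), 867--888.

\bibitem{IR} A. Itai and M. Rodeh, Symmetry breaking in distributed networks, \emph{Inform. and Comput.} 88 (1990), 60--87.

\bibitem{KK} G. Keller and M. K\"unzle, Transfer operators for coupled map lattices, \emph{Ergodic Theory Dynam. Systems} 12 (1992), 297--318.

\bibitem{KL} G. Keller and C. Liverani, Uniqueness of the SRB measure for piecewise expanding weakly coupled map lattices in any dimension, \emph{Comm. Math. Phys.} 262 (2006), 33--50.

\bibitem{LY73} A. Lasota and J. A. Yorke, On the existence of invariant measures for piecewise monotonic transformations, \emph{Trans. Amer. Math. Soc.} 186 (1973), 481--488.

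\bibitem{LY82} A. Lasota and J. A. Yorke, Exact dynamical systems and the Frobenius--Perron operator, \emph{Trans. Amer. Math. Soc.} 273 (1982), 375--384.

\bibitem{dM} A. de Maere, Phase transition and correlation decay in coupled map lattices, \emph{Comm. Math. Phys.} 297 (2010), 229--264.

\bibitem{MS} C. Maes and S. Shlosman, Rotating states in driven clock- and XY-models, \emph{J. Stat. Phys.} 144 (2011), 1238--1246.

\bibitem{P} L. Ponselet, \emph{Phase transitions in probabilistic cellular automata}, thesis, 2013, arXiv:1312.3612.

\bibitem{T} A. L. Toom, Stable and attractive trajectories in multicomponent systems, in \emph{Multicomponent Random Systems}, Dekker, 1980, 549--575.

\end{thebibliography}

\end{document}
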